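\documentclass{article}

\usepackage{amsmath,amssymb,latexsym}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\newenvironment{pf}{{\bf Proof.}}{\hfill$\Box$\\[1mm]}

\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\wt}{\mathrm{wt}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\triangleright}

\begin{document}
\begin{center}
{\LARGE Fourier Series and Riesz Transforms on\\[1mm]
Quantum Flag Manifolds}\\[1cm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
On an arbitrary quantized generalized flag manifold the orthogonal
projections onto the polynomials of degree at most $k$ are shown to be
completely bounded, uniformly in $k$. Hence the Fourier series of every
continuous function converges uniformly. In $L^p$, $1<p<\infty$, it
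converges unconditionally. Both statements are false for $q=1$. For
Kr\"ahmer's Dirac operator $D$ on an irreducible flag manifold the Riesz
transform is bounded: the $L^p$-norm of $[D,f]$ is equivalent to that of
the square root of the Laplacian applied to $f$.
\end{abstract}

\section{Introduction}
In [Kr] U. Kr\"ahmer defined a Dirac operator $D$ on every irreducible
quantum flag manifold $M_q$. He proved that its commutators are bounded and
realize the calculus of I. Heckenberger and S. Kolb [HK]. Later work has
dealt mostly with the spectrum of such operators [DD, Ma] and with the
metric they induce on the state space [AKK, MK]. Little is known about two
basic questions of analysis. Do expansions in eigenfunctions converge in
other norms than that of $L^2$? Does the $L^p$-norm of $[D,f]$ measure the
same smoothness as the Laplacian?\\
For $q=1$ the first answer is negative. Already on $S^2$ there are
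continuous functions whose expansion in spherical harmonics diverges, and
the partial sums are uniformly bounded on $L^p$ only for $p=2$ [BC].\\
We show that quantization removes these obstructions. Let $M=G/P$ be any
generalized flag manifold, irreducible or not. Let $P_k$ be the orthogonal
projection onto the polynomials of degree at most $k$ on $M_q$, so that
$P_kf$ is a partial sum of the Peter-Weyl series of $f$. Our main results
are the following.
\begin{enumerate}
\item The $P_k$ are completely bounded on $C(M_q)$, uniformly in $k$. Hence
$P_kf\to f$ in norm for every continuous $f$, and also for every
$f\in L^p(M_q)$, $1\le p<\infty$ (Theorem~\ref{A}, Corollary~\ref{conv}).
\item For $1<p<\infty$ the series $\sum_k(P_k-P_{k-1})f$ converges
unconditionally in $L^p(M_q)$ (Theorem~\ref{B}).
\item If $M$ is irreducible and $\Lap$ is the Laplacian on functions, then
$\|[D,f]\|_p$ and $\|\Lap^{1/2}f\|_p$ are equivalent for $1<p<\infty$.
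Moreover $\Lap$ has a bounded holomorphic functional calculus on $L^p$ for
every sector around the positive axis (Theorem~\ref{C}).
\end{enumerate}
We do not treat the action of $D$ on $L^p$-spinors, and we do not compute
its spectrum.\\
The closest earlier result is due to J. Obermaier [O], see also [OS]. He
proved uniform convergence of expansions in little $q$-Legendre
polynomials, which is the first statement for the zonal functions on
Podle\'s' sphere. On a general flag manifold there are multiplicities and no
such formulae, and we use no special functions. For summation by regularized
means on quantum groups see [HWW]. For functional calculus and Riesz
transforms of tracial Markov semigroups see [JLX, JM]; our Haar state is not
a trace.\\
Our main tool is the Berezin transform, which was used for approximation in
[R, An, AKK, BGN]. The new observation is that for $q\ne1$ it has a spectral
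gap at zero which is uniform in the degree. So $P_k$ is a holomorphic
function of it. We then combine the conjugation method of J.-M. Combes and
L. Thomas [CT] with weighted $L^2$-estimates of kernels in the manner of
A. Hulanicki [Hu]. For the last two results we compare $P_k$ with the
compression to a corner in Y. Soibelman's Fock representation [So, SD, RY].\\
Sections~\ref{p} and \ref{f} collect background material. The gap is
established in Section~\ref{b} and the first result in Section~\ref{l}.
Sections~\ref{o} and \ref{s} develop the $L^p$-theory, and the last section
applies it to the Dirac operator.

\section{Quantum groups}\label{p}
Standard facts used without comment can be found in [KS, J].\\
Let $\mathfrak g$ be a complex simple Lie algebra with simple roots
$\alpha_i$, Weyl vector $\rho$ and dominant integral weights $\mathbf P^+$.
We normalize $\langle\cdot,\cdot\rangle$ so that short roots have square
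length 2, and put $\mu_i:=2\langle\mu,\alpha_i\rangle/\langle\alpha_i,\alpha_i\rangle$
and $q_i:=q^{\langle\alpha_i,\alpha_i\rangle/2}$. As in [Kr], the generators
of $U_q(\mathfrak g)$ satisfy
$$
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\quad
\Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\quad E_i^*=K_iF_i .
$$
We assume $0<q<1$. The case $q>1$ of [Kr] is isomorphic to this one, with
the roles of $E_i$ and $F_i$ exchanged.\\
We write $\lesssim$ and $\simeq$ for inequalities up to constants which may
depend on $\mathfrak g$, $q$, the flag manifold and the exponent $p$, but
never on the degree or on the module under consideration. The letter
$\delta$ denotes such a constant in $(0,1)$. It may increase from line to
line.\\
A module is a finite-dimensional $*$-representation of type 1. Inner
products are linear in the second variable. The irreducible module $V_\mu$
has unit highest and lowest weight vectors $v=v_\mu$ and $v^-$. Its vectors
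of weight $\mu-\gamma$ are said to have depth $\gamma$. On $\End(V_\mu)$ we
have the states
$$
\varphi:=\mathrm{Tr}(K_{2\rho}\,\cdot\,)/\dim_qV_\mu,\qquad
\varphi':=\mathrm{Tr}(K_{-2\rho}\,\cdot\,)/\dim_qV_\mu .
$$
The second is the unique state invariant under
$x\mapsto X_{(1)}xS(X_{(2)})$. Let $p_v$ be the projection onto $v$. By
Weyl's formula
\begin{equation}\label{theta}
\theta_\mu:=\varphi'(p_v)=\frac{q^{-2\langle\rho,\mu\rangle}}{\dim_qV_\mu}
=\prod_{\alpha>0}\frac{1-q^{2\langle\rho,\alpha\rangle}}{1-q^{2\langle\mu+\rho,\alpha\rangle}}\simeq1 .
\end{equation}
For modules $V,W$ there is an intertwiner $\check R:V\otimes W\to W\otimes V$
of the form
\begin{equation}\label{braid}
\check R(\xi\otimes\eta)=\sum_{\gamma\ge0}
q^{\langle\wt\xi-\gamma,\,\wt\eta+\gamma\rangle}\sum_jX_{\gamma j}\eta\otimes Y_{\gamma j}\xi .
\end{equation}
Here $X_{\gamma j}$ and $Y_{\gamma j}$ are universal polynomials in the $E_i$
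and the $F_i$, of weights $\gamma$ and $-\gamma$, and the term $\gamma=0$ is
a multiple of $\eta\otimes\xi$ with $X_0\otimes Y_0=1\otimes1$ [Ja, Chapter~7].

\begin{prop}\label{est}
Fix $n\in\mathbb N$. The constants below depend on $n$.\\
(i) If $y\in V_\nu$ has depth $\gamma\neq0$ of height at most $n$, then
$\max_i\|E_iy\|\simeq\|y\|$.\\
(ii) If $y$ is a weight vector with $|\langle\wt y,\alpha_i\rangle|\le n$ and
$E_i^{k+1}y=0$, then $\|E_iy\|\lesssim q_i^{-k}\|y\|$.
\end{prop}
\begin{pf}
At the $j$-th place of a $U_{q_i}(\mathfrak{sl}_2)$-string of highest weight
$l$ the operator $E_i^*E_i$ acts by $q_i^{l-2j}[j]_{q_i}[l-j+1]_{q_i}$. This
gives (ii) and the upper bound in (i).\\
For the lower bound we use Lusztig's Casimir operator [L, 6.1]. It has the
form $\Omega=1+\sum_{\gamma'>0}\Omega_{\gamma'}$, where $\Omega_{\gamma'}$ is
a fixed finite sum of terms $X^*X'$ with $X,X'$ polynomials in the $E_i$ of
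weight $\gamma'$. It acts on $y$ by the scalar
$$
q^{\langle\nu+\rho,\nu+\rho\rangle-\langle\nu-\gamma+\rho,\nu-\gamma+\rho\rangle}
\le q^{2\langle\rho,\gamma\rangle}\le q^2 .
$$
Only $\gamma'\le\gamma$ contribute, and by the upper bound each of these
terms has norm $\lesssim\max_i\|E_iy\|$. So
$(1-q^2)\|y\|\le\|(1-\Omega)y\|\lesssim\max_i\|E_iy\|$.
\end{pf}
The algebra $\mathbb C_q[G]$ is spanned by the matrix coefficients
$u_{\xi\eta}(X):=(\xi,X\eta)$. For each module $V$ they form a unitary
$u\in\End(V)\otimes\mathbb C_q[G]$. The Haar state $h$ satisfies
$$
(\id\otimes h)(u^*(x\otimes1)u)=\varphi(x),\qquad
(\id\otimes h)(u(x\otimes1)u^*)=\varphi'(x)
$$
on $V_\mu$, and
\begin{equation}\label{mod}
h(u_{\xi\eta}^*g)=q^{2\langle\rho,\wt\xi+\wt\eta\rangle}h(gu_{\xi\eta}^*).
\end{equation}
Let $C(G_q)$ be the $C^*$-completion and $\A=L^\infty(G_q)$ the von Neumann
algebra of $h$. We call an element \emph{neutral} if it is invariant under
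left and right translation by the maximal torus. Neutral elements lie in the
centralizer of $h$.\\
A linear functional $\omega$ on $\mathbb C_q[G]$ acts on every module by
$(\id\otimes\omega)(u)$ and on $\mathbb C_q[G]$ by
$\omega\tr f:=f_{(1)}\omega(f_{(2)})$. We use the same letter for all these
operators. The functionals then form the $*$-algebra $\prod_\nu\End(V_\nu)$,
which contains $U_q(\mathfrak g)$, and $\tr$ is a $*$-representation for the
inner product $h(f^*g)$. We write $\|\omega\|$ for the operator norm on
$L^2(G_q)$ and $\|\omega\|_*$ for the norm as a functional on $C(G_q)$. Then
$\|\omega\|\le\|\omega\|_*$, and the completely bounded norm of $\omega\tr$
on $\A$ is at most $\|\omega\|_*$.\\
Let $\varrho$ be the density of $h$ in Haagerup's $L^1(\A)$ and put
$\|f\|_p:=\|f\varrho^{1/p}\|_p$. The completions $L^p(G_q)$ form an
interpolation scale [Ko]. All maps that we consider on these spaces are
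\emph{homogeneous}: they commute with the modular group up to a fixed
character. For such a map $\Theta$ the one-sided and the symmetric embeddings
into $L^p$ give proportional operators. In particular $\Theta$ and
$f\mapsto\Theta(f^*)^*$ have equivalent $L^p$-norms. If $\omega$ shifts
weights by a fixed amount, then $\omega\tr$ is homogeneous and has norm
$\lesssim\|\omega\|_*$ on every $L^p$. Indeed, for a state this map is
positive and preserves $h$, so [HJX, Theorem~5.1] applies.

\section{Quantum flag manifolds}\label{f}
Let $\mu\in\mathbf P^+$. Put $c_\xi:=u_{\xi v}$ for $\xi\in V_\mu$, and let
$\bc:=u(v\otimes1)$ be the column with these entries. It satisfies
$\bc^*\bc=1$. For $x\in\End(V_\mu)$ define
$$
[x]:=u^*(x\otimes1)u,\qquad \sigma_\mu(x):=[x]_{vv}=\bc^*(x\otimes1)\bc,
\qquad B_\mu:=\sigma_\mu(\End(V_\mu)).
$$
We have $X\tr[x]_{\xi\eta}=[x]_{S(X_{(1)})^*\xi,\,X_{(2)}\eta}$. In particular
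\begin{equation}\label{der}
E_i\tr[x]_{\xi v}=-q_i^{-2}[x]_{F_i\xi,\,v}.
\end{equation}
Applying first the $E_i$ and then the $F_i$ one recovers all entries of $[x]$
from $\sigma_\mu(x)$. So $\sigma_\mu$ is injective. The presentation of
$V_\mu^*\otimes V_\mu$ as a cyclic module [L, 23.3] gives
\begin{equation}\label{prv}
B_\mu=\{f\in\mathbb C_q[G]\ |\ f\text{ has weight }0\text{ for }\tr,\
E_i^{\mu_i+1}\tr f=0\ \forall i\}.
\end{equation}
Let $P_\mu$ be the orthogonal projection of $L^2(G_q)$ onto $B_\mu$. By
(\ref{prv}) it is the action of a functional.\\
Every generalized flag manifold $M$ is the orbit of the highest weight line
in some $V_{\mu_0}$. Its Levi subalgebra $U_q(\mathfrak l)$ is generated by
the $K_\lambda$ and the $E_i,F_i$ with $\langle\mu_0,\alpha_i\rangle=0$. The
algebra $\mathbb C_q[M]$ of $U_q(\mathfrak l)$-invariants is by (\ref{prv})
the increasing union of the spaces $B_{k\mu_0}$. We call $B_{k\mu_0}$ the
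polynomials of degree at most $k$. If the basis of each $V_\nu$ is adapted to
the conditions in (\ref{prv}), then $P_{k\mu_0}f$ is a partial sum of the
Peter-Weyl series of $f$. The closures of $\mathbb C_q[M]$ are denoted by
$C(M_q)$, $L^p(M_q)$ and $\N=L^\infty(M_q)$.

\section{The Berezin transform}\label{b}
By (\ref{mod}) we have for $y\in\End(V_\mu)\otimes\A$
\begin{equation}\label{kms}
h(\bc^*y\bc)=\theta_\mu^{-1}(\varphi\otimes h)(y\bc\bc^*).
\end{equation}
Put $\|x\|_2:=\varphi(x^*x)^{1/2}$. Then (\ref{kms}) shows that the adjoint
of $\sigma_\mu$ is the unital completely positive map
$$
T_\mu(f):=\theta_\mu^{-1}(\id\otimes h)(\bc f\bc^*).
$$
The invariance of $h$ gives $[T_\mu(f)]=T_\mu(f_{(2)})\otimes f_{(1)}$. So the
Berezin transform $\sigma_\mu T_\mu$ is the action of the state
$$
\beta_\mu(f):=\theta_\mu^{-1}h(zfz^*),\qquad z:=u_{vv}.
$$
Its support projection is $P_\mu$. By Schur orthogonality it acts on a module
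$V$ as
\begin{equation}\label{sing}
\beta_\mu=J^*p_\mu J .
\end{equation}
Here $J:V\to V_\mu\otimes V$ maps $y$ to $v\otimes y$, and $p_\mu$ is the
projection onto the highest weight vectors of weight $\mu$.\\
The scales attached to $\mu$ are
$$
t_i:=q^{\langle\mu,\alpha_i\rangle},\qquad
t^\gamma:=\prod_it_i^{|m_i|}\quad\text{for }\gamma=\sum_im_i\alpha_i .
$$

\begin{prop}\label{gap}
There is $c>0$ such that the spectrum of $\beta_\mu$ lies in
$\{0\}\cup[c,1]$ for all $\mu\in\mathbf P^+$. Hence
$\|\sigma_\mu(x)\|_2\simeq\|x\|_2$.
\end{prop}
\begin{pf}
Let $w\in V_\mu\otimes V$ be a unit highest weight vector of weight $\mu$.
Write $w=\sum_\gamma w_\gamma$, where the first leg of $w_\gamma$ has depth
$\gamma$. By (\ref{sing}) it suffices to show $\|w_0\|\gtrsim1$.\\
Let $\Phi:V_\mu\to V_\mu\otimes V$ be the isometric intertwiner with
$\Phi v=w$. The state $x\mapsto\varphi'(\Phi^*(x\otimes1)\Phi)$ is invariant,
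so it equals $\varphi'$. Therefore
$\theta_\mu(w,(x\otimes1)w)\le\varphi'(x)$ for $x\ge0$. This gives
$$
\|w_\gamma\|^2\le q^{2\langle\rho,\gamma\rangle}\mathcal P(\gamma),
$$
where $\mathcal P$ is Kostant's partition function. The right-hand side is
summable. So there is an $n$, independent of $\mu$ and $V$, such that the
$w_\gamma$ with $\gamma$ of height at most $n$ carry half of $\|w\|^2$.\\
The equation $E_iw=0$ means
$$
(E_i\otimes1)w_{\gamma+\alpha_i}=-(K_i\otimes E_i)w_\gamma .
$$
By iteration $(1\otimes E_i^m)w_\gamma$ is a multiple of
$(E_i^m\otimes1)w_{\gamma+m\alpha_i}$. For height at most $n$ this vanishes
as soon as $m-\mu_i$ exceeds a constant, since then $\mu-\gamma-m\alpha_i$ is
not a weight of $V_\mu$. By Proposition~\ref{est}(ii),
$$
\|(K_i\otimes E_i)w_\gamma\|\lesssim t_i\,t_i^{-1}\|w_\gamma\|=\|w_\gamma\| .
$$
Now Proposition~\ref{est}(i) yields
$\|w_\gamma\|\lesssim\sum_i\|w_{\gamma-\alpha_i}\|$ for $\gamma\neq0$. By
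induction $\|w_\gamma\|\lesssim\|w_0\|$ up to height $n$, and the claim
follows.
\end{pf}

\section{The Lebesgue constants}\label{l}
Fix the module $W:=V_{2\rho}$. For unit weight vectors $w,w'\in W$ and a
functional $\omega$ put $\omega^{ww'}(f):=\omega(u_{ww'}f)$. Its action on a
module $V$ is the $(w,w')$-block of the action of $\omega$ on $W\otimes V$.
We call a family $(\omega_\mu)$ of functionals \emph{local} if
$$
\|\omega_\mu^{ww'}\|\lesssim t^{\wt w-\wt w'}\quad\forall w,w' .
$$
Here $\mu$ may range over any subset of $\mathbf P^+$.

\begin{prop}\label{alg}
Local families form a $*$-algebra. If $(\omega_\mu)$ is local and
$\|(\zeta-\omega_\mu)^{-1}\|\lesssim1$ for $\zeta$ on a contour, then these
resolvents are local, uniformly in $\zeta$.
\end{prop}
\begin{pf}
The first claim follows from $t^\gamma t^{\gamma'}\le t^{\gamma+\gamma'}$.\\
Fix $w,w'$ with $\wt w-\wt w'=\sum_im_i\alpha_i$. For $R\ge1$ put
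$\tau_i:=\min(1,Rt_i)$. Let $\Lambda$ act on the vectors of depth
$\sum_in_i\alpha_i$ in $W$ by $\prod_i\tau_i^{\pm n_i}$. We choose the signs
so that conjugation by $\Lambda\otimes1$ multiplies the $(w,w')$-block by
$\prod_i\tau_i^{-|m_i|}$.\\
This conjugation leaves a block of $\omega_\mu$ unchanged unless its weight
difference involves some $\alpha_i$ with $\tau_i<1$. In that case the block
has norm $\lesssim1/R$ both before and after conjugation. So for a fixed
large $R$ the resolvent of the conjugated operator is still uniformly
bounded. Hence the $(w,w')$-block of $(\zeta-\omega_\mu)^{-1}$ has norm
$\lesssim\prod_i\tau_i^{|m_i|}\lesssim t^{\wt w-\wt w'}$.
\end{pf}

\begin{prop}\label{loc}
The families $\beta_\mu$, $P_\mu$ and $\beta_\mu^{-1}P_\mu$ are local.
\end{prop}
\begin{pf}
The Cauchy-Schwarz inequality gives
$$
\|\beta_\mu^{ww'}\|_*\le\beta_\mu(u_{ww'}u_{ww'}^*)^{1/2}\lesssim\|zu_{ww'}\|
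\le\sum_\nu\|(v\otimes w)_\nu\|\,\|(v\otimes w')_\nu\| .
$$
The index $\nu$ denotes isotypic components in $V_\mu\otimes W$. It takes a
bounded number of values. The vector $(v\otimes w)_\nu$ has depth
$\gamma=\nu-\mu-\wt w$, which is bounded. A monomial $X$ of weight $\gamma$
in the $E_i$ maps $v\otimes w$ to $t^\gamma v\otimes Xw$. Iterating
Proposition~\ref{est}(i) we get $\|(v\otimes w)_\nu\|\lesssim t^\gamma$. So
$\beta_\mu$ is local. The other two families are contour integrals of its
resolvent by Proposition~\ref{gap}, and Proposition~\ref{alg} applies.
\end{pf}
To estimate kernels we need a weight. Let $Z$ be the operator
$q^{2\langle\rho,\mu\rangle}K_{-2\rho}$ on $V_\mu$. It acts at depth $\gamma$
by $q^{2\langle\rho,\gamma\rangle}$. The definition of $\varphi$ gives
\begin{equation}\label{vol}
\varphi(Z^2)=q^{4\langle\rho,\mu\rangle}\simeq(\dim_qV_\mu)^{-2}.
\end{equation}
Let $w_+$ be the unit highest weight vector of $W$. Let $w$ run through an
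orthonormal weight basis of $W$, and let $\gamma(w)$ be its depth.

\begin{prop}\label{wei}
We have $\sigma_\mu(Z^{-2})\lesssim\sum_wt^{-2\gamma(w)}u_{w_+w}u_{w_+w}^*$.
\end{prop}
\begin{pf}
The operator $N:=\check R^*\check R$ on $V_\mu\otimes W$ is an intertwiner.
So it commutes with $u_{13}u_{23}$, that is,
$$
u_{13}^*N_{12}u_{13}=u_{23}N_{12}u_{23}^* .
$$
We take the diagonal entry at $v\otimes w_+$. By (\ref{braid}),
$\check R(\xi\otimes w_+)=w_+\otimes K_{2\rho}\xi$. So on the left we get
$\sigma_\mu(K_{4\rho})=q^{4\langle\rho,\mu\rangle}\sigma_\mu(Z^{-2})$. On the
right we get
$$
\sum_{w,w'}u_{w_+w}\,(\check R(v\otimes w),\check R(v\otimes w'))\,u_{w_+w'}^* ,
$$
where only $w,w'$ of equal weight contribute. Since $F_i=K_i^{-1}E_i^*$,
Proposition~\ref{est}(i) gives $\|Y_{\gamma j}v\|\lesssim t^{-\gamma}$ for the
finitely many $\gamma$ that occur in (\ref{braid}). Hence
$$
\|\check R(v\otimes w)\|\lesssim q^{\langle\mu,\wt w\rangle}
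=q^{2\langle\rho,\mu\rangle}t^{-\gamma(w)},
$$
and the claim follows.
\end{pf}

\begin{thm}\label{A}
If $(\omega_\mu)$ is local and $\omega_\mu=P_\mu\omega_\mu P_\mu$, then
$\|\omega_\mu\|_*\lesssim1$. In particular
$$
\sup_{\mu\in\mathbf P^+}\|P_\mu\|_*<\infty .
$$
\end{thm}
\begin{pf}
Write $\omega=\omega_\mu$. We have $\omega(f)=h(\kappa^*f)$ with a neutral
$\kappa\in B_\mu$. Fix $w$ and put $g:=u_{w_+w}^*\kappa$ and
$\omega':=\omega^{w_+w}$. Then $\omega'(f)=h(g^*f)$.\\
The element $g$ lies in the span $\mathcal X$ of the $u_{\zeta w}^*b$ with
$\zeta\in W$ and $b\in B_\mu$. This is a left subcomodule of
$\mathbb C_q[G]$ of quantum dimension $\lesssim(\dim_qV_\mu)^2$. The same
holds for its image $\mathcal Y:=\omega'\tr\mathcal X$, and $\mathcal Y$ has
weight $-2\rho$ for $\tr$.\\
By the orthogonality relations $\|u_{\xi y}\|_2^2=\varphi(|\xi\rangle\langle\xi|)\|y\|^2$.
So the counit has $L^2$-norm $\simeq(\dim_q\mathcal Y)^{1/2}$ on $\mathcal Y$.
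Therefore
$$
\|g\|_2^2=\omega'(g)=\varepsilon(\omega'\tr g)\lesssim
\dim_qV_\mu\cdot t^{\gamma(w)}\|g\|_2 .
$$
With Proposition~\ref{wei} we obtain
$$
h(\kappa^*\sigma_\mu(Z^{-2})\kappa)\lesssim(\dim_qV_\mu)^2 .
$$
Averaging over the two torus actions does not change $\omega(f)$ and does not
increase $\|f\|$. So let $f$ be neutral. Then
$h(f^*\sigma_\mu(Z^2)f)\le\|f\|^2\varphi(Z^2)$. Inserting
$1=\bc^*Z^{-1}Z\bc$ we get
$$
|\omega(f)|^2\le h(\kappa^*\sigma_\mu(Z^{-2})\kappa)\,h(f^*\sigma_\mu(Z^2)f)
\lesssim\|f\|^2
$$
by (\ref{vol}). The last claim follows from Proposition~\ref{loc}.
\end{pf}
From now on we fix $\mu_0\ne0$ and hence $M$. We abbreviate the index
$k\mu_0$ to $k$. Since the polynomials are dense we have:

\begin{cor}\label{conv}
The $P_k$ are completely bounded on $C(M_q)$ and bounded on $L^p(M_q)$,
$1\le p\le\infty$, uniformly in $k$. We have $P_kf\to f$ in norm for all
$f\in C(M_q)$ and for all $f\in L^p(M_q)$, $p<\infty$.
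\end{cor}

\section{The Fock space}\label{o}
The description of $\N$ as a type I factor is known [So, SD, RY]. We derive
it in the form that we need.\\
Let $a:=c_{v^-}$ for the module $V_1$, and let $w_0$ be the longest element
of the Weyl group. For weight vectors $\xi,\eta$ in any module we have
[So], [J, 9.1.5]
\begin{equation}\label{qc}
au_{\xi\eta}=q^{\langle w_0\mu_0,\wt\xi\rangle-\langle\mu_0,\wt\eta\rangle}u_{\xi\eta}a .
\end{equation}
So $a$ is normal, and the neutral element $e:=a^*a$ commutes with each
$u_{\xi\eta}$ up to an integral power of $q^2$. For weight vectors
$\xi\in V_k$ we get $ec_\xi=q^{-2d(\xi)}c_\xi e$, where $d(\xi)\ge1$ unless
$\xi$ is a multiple of $v^-$.\\
Products of the $c_\xi$ are computed by projecting onto the highest
component, $c_\xi c_\eta=c_{\xi\otimes\eta}$. In particular $a^k=c_{v^-}$ for
$V_k$, and $h(e^k)=\theta_k$. Expanding the product (\ref{theta}) gives
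$$
h(e^k)=\sum_{d\ge0}m_dq^{2kd}\quad\forall k\ge0,
$$
with $m_0>0$ and $0\le m_d\lesssim\delta^d$. So $e$ has no kernel and its
eigenvalues are powers of $q^2$. Its spectral projections $r_j$ for the
intervals $[q^{2j},1]$ satisfy
$$
h(1-r_j)\lesssim\delta^j .
$$
Let $Y_k:=(1\otimes r_0)\bc$, with $\bc$ the column for $V_k$. Let
$\pi_k\in\N$ be the range projection of $Y_k^*Y_k$. It is neutral, and
$\pi_0=r_0$.

\begin{prop}\label{fock}
The algebra $\N$ is a type I factor, and $\pi_0$ is a minimal projection.
The $\pi_k$ have finite rank and increase, and $\pi_k\ge r_k$. We have
$Y_kY_k^*=\Gamma_k\otimes r_0$ with matrices $\Gamma_k\gtrsim1$.
\end{prop}
\begin{pf}
We have $c_\xi r_0=0$ for $\xi\perp v^-$. So
$r_0\sigma_k(x)r_0=(v^-,xv^-)r_0$, and $r_0$ is minimal. Hence
$Y_kY_k^*=\Gamma_k\otimes r_0$, and $\pi_k$ is a finite sum of projections
equivalent to $r_0$. The right ideal $\pi_k\A$ is spanned by the
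$c_\xi^*r_0\A$ with $\xi\in V_k$. It follows that
\begin{equation}\label{supp}
c_\xi^*\pi_j\A\subset\pi_{k+j}\A\quad\forall\xi\in V_k .
\end{equation}
Since $a^*r_0\A=r_0\A$, the $\pi_k$ increase. For an orthonormal weight basis
of $V_1$ we have $1-e=\sum_{\xi\ne v^-}c_\xi^*c_\xi$, and
$c_\xi r_k\in r_{k-1}\A$ for these $\xi$. So $r_k\le\pi_k$ by induction. Thus
$\pi_k\to1$, and $\N$ is a type I factor.\\
Let $\eta\in V_k$ and $x:=|\eta\rangle\langle v^-|$. Then
$\sigma_k(x)=c_\eta^*a^k$ and $\|x\|_2^2=\theta_k\|\eta\|^2$. By (\ref{mod})
the element $a$ lies in the centralizer of $h$. So Proposition~\ref{gap} gives
$h(c_\eta c_\eta^*e^k)\gtrsim\|\eta\|^2$. As $\|e^k-r_0\|\le q^{2k}$, we get
for large $k$
$$
h(r_0)(\eta,\Gamma_k\eta)=h(c_\eta c_\eta^*r_0)\gtrsim\|\eta\|^2 .
$$
For the finitely many remaining $k$ define the contraction
$I:V_k\to V_{k+j}$ by $c_{I\eta}=a^jc_\eta$. It is injective because
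$\mathbb C_q[G]$ is a domain [J, 9.1.9], and $\Gamma_k=I^*\Gamma_{k+j}I$. So
these $\Gamma_k$ are invertible too.
\end{pf}
Put $\Pi_kf:=\pi_kf\pi_k$. This is an orthogonal projection on $L^2(G_q)$ and
a contraction on all $L^p$. The next result says that the corner
$\pi_k\N\pi_k$ and the space $B_k$ approximate each other.

\begin{prop}\label{corner}
Let $j\ge0$.\\
(i) For $b\in\pi_k\N\pi_k$ there is $x'\in\End(V_{k+j})$ with
$\|x'\|\lesssim\|b\|$ and
$$
\|b-\sigma_{k+j}(x')\|\lesssim\delta^j\|b\|,\qquad
\|b-\sigma_{k+j}(x')\|_2\lesssim\delta^j\|b\|_2 .
$$
(ii) For $x\in\End(V_k)$ and $\xi=v$ or $\xi=F_iv$ we have
$$
\|(1-\Pi_{k+j})[x]_{\xi v}\|_2\lesssim\delta^j\|\xi\|\,\|x\|_2 .
$$
\end{prop}
\begin{pf}
For neutral $y\in\A$ the matrix $(\id\otimes h)(y\bc\bc^*y^*)$ preserves
weights and is at most $h(y^*y)$. So (\ref{kms}) gives
\begin{equation}\label{col}
\|(x\otimes y)\bc\|_2\lesssim\|x\|_2\|y\|_2 .
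\end{equation}
(i) By Proposition~\ref{fock} we can write $b=\bc^*(x\otimes r_0)\bc$ with
$\|x\|\lesssim\|b\|$. By (\ref{kms}),
$$
\|b\|_2^2=\theta_k^{-1}h(r_0)\,\varphi(x^*\Gamma_kx\Gamma_k)\gtrsim\|x\|_2^2 ,
$$
since $\Gamma_k$ preserves weights. Put $x':=IxI^*$ with $I$ as in the last
proof. Then
$$
b-\sigma_{k+j}(x')=\bc^*(x\otimes(r_0-e^j))\bc .
$$
Now use $\|r_0-e^j\|\le q^{2j}$ and (\ref{col}).\\
(ii) We have $[x]_{\xi v}=\bc_\xi^*(x\otimes1)\bc$ with the column
$\bc_\xi:=u(\xi\otimes1)$ of norm $\|\xi\|$. By (\ref{col}),
$$
\|\bc_\xi^*(x\otimes(1-r_j))\bc\|_2\lesssim\delta^j\|\xi\|\,\|x\|_2 .
$$
It suffices to show that $\bc_\xi^*(x\otimes r_j)\bc$ is fixed by
$\Pi_{k+j+n}$ for a constant $n$. For $\xi=v$ this follows from (\ref{supp})
and $r_j\le\pi_j$. Let $\xi=F_iv\neq0$. It is a multiple of the projection of
$F_iv\otimes v\in V_1\otimes V_{k-1}$ onto $V_k$. So the entries of
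$\bc_\xi^*$ are sums of products $c_\eta^*y^*$ with $\eta\in V_{k-1}$ and $y$
a matrix coefficient of $V_1$. By (\ref{qc}) we have
$y^*r_j\in r_{j+n}\A$ for a constant $n$, and (\ref{supp}) applies again.
\end{pf}

\section{Singular integrals}\label{s}
Let $L(b)$ and $R(b)$ denote the left and the right action of $b\in\N$ on the
standard Hilbert space $L^2(G_q)$. We consider sequences of operators
$\Theta_k:L^2(M_q)\to L^2(G_q)$ and the following conditions on their
operator norms.
\begin{enumerate}
\item[(S1)] For $l\le k$ and $b\in\pi_l\N\pi_l$,
$$
\|[\Theta_k,L(b)]\|+\|[\Theta_k,R(b)]\|\lesssim\delta^{k-l}\|b\| .
$$
\item[(S2)] For $l\le k$ we have $\|\Theta_k\Pi_l\|\lesssim\delta^{k-l}$, and
for $l\ge k$
$$
\|\Theta_k(1-\Pi_l)\|+\|(1-\Pi_l)\Theta_k\|\lesssim\delta^{l-k}.
$$
\end{enumerate}
For uniformly bounded sequences, (S1) is preserved by products, adjoints and
uniformly bounded resolvents.

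\begin{prop}\label{cz}
Let $\Theta_k$ be the action of functionals $\omega_k$ which shift weights by
the same amount and satisfy $\|\omega_k\|_*\lesssim1$. Assume (S1) and (S2).
Then for $1<p<\infty$ the finite sums $\sum_k\Theta_k$ are uniformly bounded
maps $L^p(M_q)\to L^p(G_q)$.
\end{prop}
\begin{pf}
Put $s_n:=\pi_n-\pi_{n-1}$, with $\pi_n=0$ for $n<0$, and
$H_{mn}f:=s_mfs_n$. Taking $b=\pi_l$ in (S1) and using (S2) we get
\begin{equation}\label{hook}
\|\Theta_kH_{mn}\|+\|H_{mn}\Theta_k\|\lesssim\delta^{|k-\max(m,n)|}.
\end{equation}
We first approximate $\Theta_k$ by a left multiplication. Choose matrix units
$e_{ij}$ of $\N$ with $e_{00}=\pi_0$, and put
$$
A_k:=\sum_i\Theta_k(e_{i0})e_{0i}\in\A,\qquad M_kf:=A_kf\pi_k .
$$
The sum is the product of a row and a column, so
$\|A_k\|\le\|\omega_k\|_*$. We have $M_kR(\pi_0)=R(\pi_0)\Theta_kR(\pi_0)$.
The map $f\mapsto A_kf$ commutes with the right action of $\N$, so its norm on
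$L^2(M_q)$ equals its norm on $L^2(M_q)\pi_0$. The same holds for $s_mA_k$ and
$A_ks_m$. Hence (\ref{hook}) gives
\begin{equation}\label{m1}
\|M_kL(s_m)\|+\|L(s_m)M_k\|\lesssim\delta^{|k-m|}.
\end{equation}
Let $l\le k$. Average $R(w)\Theta_kR(w^*)$ over the unitaries $w$ of the
matrix algebra $\pi_l\N\pi_l$. By (S1) the result $\Theta'$ differs from
$\Theta_kR(\pi_l)$ by $\lesssim\delta^{k-l}$. The operator
$\Theta'-M_kR(\pi_l)$ commutes with the right action of this matrix algebra.
So its norm is that of its compression by $R(\pi_0)$, which is the compression
of $\Theta'-\Theta_k$. Using (S1) once more we get
\begin{equation}\label{m2}
\|(\Theta_k-M_k)R(\pi_l)\|+\|R(\pi_l)(\Theta_k-M_k)\|\lesssim\delta^{k-l}.
\end{equation}
The maps $f\mapsto\Theta_k(f^*)^*$ satisfy the same hypotheses. So there are
also maps $M_k'f=\pi_kfA_k'$ which satisfy (\ref{m1}) and (\ref{m2}) with $L$
and $R$ exchanged.\\
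We claim that $N_k:=\Theta_k-M_k-M_k'$ satisfies
$$
\|N_kH_{mn}\|+\|H_{mn}N_k\|\lesssim\delta^{\max(|k-m|,|k-n|)}.
$$
If $n\le k$, then (\ref{m2}) and the mirror image of (\ref{m1}) give the bound
$\delta^{k-n}$. The case $m\le k$ is symmetric. If $\max(m,n)>k$, then each of
the three terms of $N_k$ either vanishes on the block or is
$\lesssim\delta^{\max(m,n)-k}$ there, by (\ref{hook}) and (\ref{m1}). This
proves the claim.\\
The $N_k$ are uniformly bounded on every $L^r$, $1<r<\infty$. Interpolation
with $L^2$ shows that
$$
H_{k+i,k+j}\,N_k\,H_{k+m,k+n}
$$
has norm $\lesssim\delta^{|i|+|j|+|m|+|n|}$ on $L^p$. Now fix $i,j,m,n$. For
different $k$ these blocks have orthogonal left supports and orthogonal right
supports, on both sides. So their sum over $k$ obeys the same bound. Summing
over $i,j,m,n$ we see that $\sum_kN_k$ is bounded on $L^p$.\\
Finally,
$$
\sum_kM_kf=\sum_{i,m}A^{im}\sum_ks_{k+m}f\pi_k,\qquad
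A^{im}:=\sum_ks_{k+i}A_ks_{k+m}.
$$
The space $L^p(M_q)$ is a Schatten class. The inner sum is a block triangular
truncation, so it is bounded on $L^p(M_q)$, uniformly in $m$, by Macaev's
theorem [GK, Chapter~III]. We have $\|A^{im}\|\lesssim1$. By (\ref{m1}),
multiplication by $A^{im}$ has norm $\lesssim\delta^{|i|+|m|}$ on $L^2(M_q)$.
By interpolation the same holds on $L^p(M_q)$. So $\sum_kM_k$ is bounded, and
by symmetry so is $\sum_kM_k'$.
\end{pf}
Put $Q_k:=P_k-P_{k-1}$, with $P_{-1}:=0$.

\begin{prop}\label{s1}
The $P_k$ satisfy (S1). The $Q_k$ satisfy (S1) and (S2).
\end{prop}
\begin{pf}
Condition (S2) follows from Propositions~\ref{gap} and \ref{corner} and by
taking adjoints. By Proposition~\ref{gap} it suffices to prove (S1) for
$\Phi:=\beta_k\tr$.\\
Let $m\le k$ and $x\in\End(V_m)$. Then
$\Phi(\sigma_m(x))=(\psi\otimes\id)([x])$ with the state
$\psi:=\beta_k\circ\sigma_m$. Let $z:=u_{vv}$ for $V_1$. Pairing $z^mz^{*k}$
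with $z^{*(k-m)}$ and using $h(z^nz^{*n})=\theta_n$, we obtain
$$
\psi(p_v)=\theta_k^{-1}\|z^mz^{*k}\|_2^2\ge\theta_k/\theta_{k-m}.
$$
So $1-\psi(p_v)\lesssim\delta^{k-m}$ by (\ref{theta}), and therefore
$$
\|\Phi(\sigma_m(x))-\sigma_m(x)\|\lesssim\delta^{k-m}\|x\| .
$$
Take $m$ halfway between $l$ and $k$. Then Proposition~\ref{corner}(i) gives
$\|\Phi(b)-b\|\lesssim\delta^{k-l}\|b\|$ for all $b\in\pi_l\N\pi_l$. This
applies to $bb^*$ as well.\\
The map $\Phi$ is unital and completely positive and preserves $h$. So its
Stinespring dilation yields
$$
\|\Phi(bf)-\Phi(b)\Phi(f)\|_2\le\|\Phi(bb^*)-\Phi(b)\Phi(b)^*\|^{1/2}\|f\|_2 .
$$
This proves the estimate for $L(b)$. The one for $R(b)$ follows because $\Phi$
commutes with the modular conjugation.
\end{pf}
Theorem~\ref{A} and Propositions~\ref{cz} and \ref{s1}, applied to
$\Theta_k=m_kQ_k$, give:

\begin{thm}\label{B}
Let $M$ be any generalized flag manifold and $1<p<\infty$. For all bounded
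sequences $(m_k)$ of scalars and all $f\in L^p(M_q)$,
$$
\Bigl\|\sum_km_kQ_kf\Bigr\|_p\lesssim\sup_k|m_k|\,\|f\|_p .
$$
In particular $\sum_kQ_kf$ converges unconditionally to $f$.
\end{thm}

\section{The Dirac operator}\label{d}
Now let $M$ be irreducible, and let $\mu_0$ be the fundamental weight dual to
the unique simple root $\alpha_r$ outside $\mathfrak l$. We write $E:=E_r$,
$F:=F_r$ and $t:=q_r^k$. The other scales $t_i$ equal 1.\\
By [Kr, Propositions~4 and 5] and their counterparts for $D_+$, the commutator
$[D,f]$ is multiplication by $\sum_j(X_j\tr f)\otimes\gamma_j$. Here the
$\gamma_j$ are linearly independent matrices, and the $X_j$ are a basis of the
quantum tangent space, the restriction of
$U_q(\mathfrak l)E+U_q(\mathfrak l)F$ to $\mathbb C_q[M]$. We denote by
$\|[D,f]\|_p$ the $L^p$-norm of this matrix.\\
The elements $E\tr f$ lie in a single isotypic component for
$U_q(\mathfrak l)$, and so do the $F\tr f$. On such a component every element
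of $U_q(\mathfrak l)$ acts like a bounded functional, namely one given by a
polynomial density on the quantum Levi subgroup. Hence
\begin{equation}\label{dirac}
\|[D,f]\|_p\simeq\|E\tr f\|_p+\|F\tr f\|_p .
\end{equation}
The Laplacian $\Lap$ is the operator on $\mathbb C_q[M]$ with
$h(f^*\Lap f)=\|E\tr f\|_2^2$. By Schur's lemma it agrees up to a constant
with $\partial^*\partial$ and with $\bar\partial^*\bar\partial$ for every
invariant Hermitian metric. Since $M$ is a symmetric space, each $V_\nu$
contains at most one $U_q(\mathfrak l)$-invariant vector up to scalars [SD].
So $\Lap$ is scalar on each isotypic component of $\mathbb C_q[M]$, and $Q_k$
projects onto a finite sum of these components. Put
$$
\Lap_k:=(tEQ_k)^*(tEQ_k)=t^2\Lap Q_k .
$$

\begin{prop}\label{eig}
For $k\ge1$ we have $\Lap_k\simeq Q_k$.
\end{prop}
\begin{pf}
The upper bound follows from (\ref{prv}) and Proposition~\ref{est}(ii).\\
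Let $y\in V_\nu$ be a unit vector with $Q_ky=y$. Decompose
$y':=v_{k-1}\otimes y$ into its isotypic components $y'_\lambda$. By
(\ref{sing}) and $\beta_{k-1}y=0$ the component of depth zero vanishes.\\
By Proposition~\ref{gap} the vector $v_k\otimes y=v_1\otimes y'$ has a
component of type $V_k$ of norm $\gtrsim1$. Only those $y'_\lambda$ with
$V_k\subset V_1\otimes V_\lambda$ contribute to it. For these
$k\mu_0-\lambda$ is a weight of $V_1$. So they are bounded in number and have
bounded depth. Proposition~\ref{est}(i) now gives
$1\lesssim\max_i\|E_iy'\|\simeq t\|Ey\|$.
\end{pf}

\begin{prop}\label{grad}
The family $tEP_k$ is local, satisfies (S1), and $\|tEP_k\|_*\lesssim1$.
\end{prop}
\begin{pf}
On $W\otimes V$ the element $tE$ acts as $tE\otimes1+K_r\otimes tE$. The first
summand has the required block structure. The second is block diagonal. A
vector in the range of $P_k$ has weight zero and lies in a sum of $E$-strings
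of highest weight at most $2k$. So its components in $V$ have bounded weight
and are killed by $E^{k+n}$ for a constant $n$. By Proposition~\ref{est}(ii)
the operator $tE$ is uniformly bounded on them. Since $P_k$ is local, so is
$tEP_k$.\\
Since $\|Fv\|\lesssim t^{-1}$, formula (\ref{der}) shows that
$$
tE\beta_k\tr f=-q_r^{-2}\,t\,[T_k(f)]_{Fv,\,v}
$$
has norm $\lesssim\|f\|$. So $\|tE\beta_k\|_*\lesssim1$. Also
$\|\beta_k^{-1}P_k\|_*\lesssim1$ by Proposition~\ref{loc} and
Theorem~\ref{A}. The product of these two functionals is $tEP_k$.\\
Let $\mathcal D$ be the self-adjoint operator with off-diagonal entries $E$
and $E^*$ on the sum of the weight spaces $0$ and $\alpha_r$ of $L^2(G_q)$.
For $y=\sigma_m(x)$ the entries of $[\mathcal D,L(y)]$ are the left
multiplications by $E\tr y$ and $E^*\tr y$. By (\ref{der}) and its adjoint,
$$
\|[t\mathcal D,L(y)]\|\lesssim q_r^{k-m}\|x\| .
$$
Let $g$ be a smooth compactly supported function with $g(s)=s$ on a
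sufficiently large fixed interval. The same bound then holds for
$g(t\mathcal D)$, by Fourier inversion. Proposition~\ref{est}(ii) gives
$tEP_k=g(t\mathcal D)P_k$. Now Proposition~\ref{corner}(i), with $m$ halfway
between $l$ and $k$, and Proposition~\ref{s1} yield (S1) for $L(b)$.\\
The same argument with the weights $0$ and $-\alpha_r$ applies to $tFP_k$. The
modular conjugation exchanges $EP_k$ and $FP_k$ up to a constant. This gives
(S1) for $R(b)$.
\end{pf}

\begin{thm}\label{C}
Let $M$ be irreducible and $1<p<\infty$.\\
(i) If $m$ is a bounded holomorphic function on a sector
$|\arg\zeta|<\vartheta$, $\vartheta>0$, then $m(\Lap)(1-P_0)$ is bounded on
$L^p(M_q)$.\\
(ii) For all $f\in\mathbb C_q[M]$ we have
$$
\|[D,f]\|_p\simeq\|E\tr f\|_p\simeq\|F\tr f\|_p\simeq\|\Lap^{1/2}f\|_p .
$$
\end{thm}
\begin{pf}
By Propositions~\ref{alg}, \ref{loc}, \ref{s1} and \ref{grad} the family
$\Lap_k$ is local and satisfies (S1). By Proposition~\ref{eig} there is a
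fixed contour in the sector which encloses the nonzero spectrum of all
$\Lap_k$, $k\ge1$. Along it
$$
m(\Lap)Q_k=\frac1{2\pi i}\oint m(t^{-2}\zeta)(\zeta-\Lap_k)^{-1}d\zeta .
$$
So these operators are local and satisfy (S1). They have functional norm
$\lesssim1$ by Theorem~\ref{A}, and they inherit (S2) from $Q_k$.
Proposition~\ref{cz} proves (i).\\
The same applies to $\Lap_k^{-1/2}Q_k$. By Proposition~\ref{grad} the
operators
$$
\Theta_k:=E\Lap^{-1/2}Q_k=(tEP_k)(\Lap_k^{-1/2}Q_k)
$$
have functional norm $\lesssim1$ and satisfy (S1). The first two estimates in
(S2) follow from $\Theta_k=\Theta_kQ_k$. For the third, write
$\Lap_k^{-1/2}Q_kf=\sigma_k(x)$. Then $\|x\|_2\lesssim\|f\|_2$ by
Proposition~\ref{gap}, and $\Theta_kf=-q_r^{-2}t[x]_{Fv,\,v}$ by (\ref{der}).
So Proposition~\ref{corner}(ii) applies. Proposition~\ref{cz} now gives
$$
\|E\tr f\|_p\lesssim\|\Lap^{1/2}f\|_p .
$$
For the converse let $g\in\mathbb C_q[M]$ with $h(g)=0$, and let $p'$ be the
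conjugate exponent. Then
$$
|h(g^*\Lap^{1/2}f)|=|h((E\tr\Lap^{-1/2}g)^*(E\tr f))|\lesssim\|g\|_{p'}\|E\tr f\|_p .
$$
Since $h(\Lap^{1/2}f)=0$, duality gives
$\|\Lap^{1/2}f\|_p\lesssim\|E\tr f\|_p$.\\
On vectors of weight zero $F^*F$ is a constant multiple of $E^*E$. So the
modular conjugation commutes with $\Lap$ and carries these estimates over to
$F$. Together with (\ref{dirac}) this proves (ii).
\end{pf}

\begin{thebibliography}{HWW}
\bibitem[AKK]{AKK} K. Aguilar, J. Kaad, D. Kyed, The Podle\'s spheres converge
to the sphere, Comm. Math. Phys. 392 (2022).
\bibitem[An]{An} A. Andersson, Berezin quantization of noncommutative
projective varieties, arXiv:1506.01454.
\bibitem[BC]{BC} A. Bonami, J.-L. Clerc, Sommes de Ces\`aro et multiplicateurs
des d\'eveloppements en harmoniques sph\'eriques, Trans. Amer. Math. Soc. 183
(1973).
\bibitem[BGN]{BGN} S. Bhattacharjee, O. Giselsson, S. Neshveyev, Cartan
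subproduct systems, arXiv:2512.17690.
\bibitem[CT]{CT} J.-M. Combes, L. Thomas, Asymptotic behaviour of
eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34
(1973).
\bibitem[DD]{DD} F. D'Andrea, L. D\k{a}browski, Dirac operators on quantum
projective spaces, Comm. Math. Phys. 295 (2010).
\bibitem[GK]{GK} I. Gohberg, M. Krein, Theory and Applications of Volterra
Operators in Hilbert Space, Amer. Math. Soc., 1970.
\bibitem[HJX]{HJX} U. Haagerup, M. Junge, Q. Xu, A reduction method for
noncommutative $L_p$-spaces and applications, Trans. Amer. Math. Soc. 362
(2010).
\bibitem[HK]{HK} I. Heckenberger, S. Kolb, The locally finite part of the dual
coalgebra of quantized irreducible flag manifolds, Proc. London Math. Soc. 89
(2004).
\bibitem[Hu]{Hu} A. Hulanicki, Subalgebra of $L_1(G)$ associated with
Laplacian on a Lie group, Colloq. Math. 31 (1974).
\bibitem[HWW]{HWW} G. Hong, S. Wang, X. Wang, Pointwise convergence of
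noncommutative Fourier series, arXiv:1908.00240.
\bibitem[J]{J} A. Joseph, Quantum Groups and Their Primitive Ideals, Springer,
1995.
\bibitem[Ja]{Ja} J. C. Jantzen, Lectures on Quantum Groups, Amer. Math. Soc.,
1996.
\bibitem[JLX]{JLX} M. Junge, C. Le Merdy, Q. Xu, $H^\infty$ functional
calculus and square functions on noncommutative $L^p$-spaces, Ast\'erisque 305
(2006).
\bibitem[JM]{JM} M. Junge, T. Mei, Noncommutative Riesz transforms -- a
probabilistic approach, Amer. J. Math. 132 (2010).
\bibitem[Ko]{Ko} H. Kosaki, Applications of the complex interpolation method
to a von Neumann algebra: non-commutative $L^p$-spaces, J. Funct. Anal. 56
(1984).
\bibitem[Kr]{Kr} U. Kr\"ahmer, Dirac operators on quantum flag manifolds,
Lett. Math. Phys. 67 (2004), arXiv:math/0305071.
\bibitem[KS]{KS} A. Klimyk, K. Schm\"udgen, Quantum Groups and Their
Representations, Springer, 1997.
\bibitem[L]{L} G. Lusztig, Introduction to Quantum Groups, Birkh\"auser, 1993.
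\bibitem[Ma]{Ma} M. Matassa, The Parthasarathy formula and a spectral triple
for the quantum Lagrangian Grassmannian of rank two, arXiv:1810.06456.
\bibitem[MK]{MK} M. H. Mikkelsen, J. Kaad, Spectral metrics on quantum
projective spaces, arXiv:2310.04052.
\bibitem[O]{O} J. Obermaier, A continuous function space with a Faber basis,
J. Approx. Theory 125 (2003).
\bibitem[OS]{OS} J. Obermaier, R. Szwarc, Polynomial bases for continuous
function spaces, in: Trends and Applications in Constructive Approximation,
Birkh\"auser, 2005.
\bibitem[R]{R} M. A. Rieffel, Matrix algebras converge to the sphere for
quantum Gromov-Hausdorff distance, Mem. Amer. Math. Soc. 168 (2004).
\bibitem[RY]{RY} N. Reshetikhin, M. Yakimov, Quantum invariant measures, Comm.
Math. Phys. 224 (2001).
\bibitem[SD]{SD} J. V. Stokman, M. S. Dijkhuizen, Quantized flag manifolds and
irreducible $*$-representations, Comm. Math. Phys. 203 (1999).
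\bibitem[So]{So} Y. Soibelman, The algebra of functions on a compact quantum
group and its representations, Leningrad Math. J. 2 (1991).
\end{thebibliography}

\end{document}
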